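\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\Lp}{\mathcal L_\psi}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\mmin}{\mu_{\min}}
\newcommand{\mmax}{\mu_{\max}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{Simultaneous equidistribution for division algebras over function fields}
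\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D_1,\dots,D_m$ be pairwise non-isomorphic central division algebras of degree $n\ge3$ over a global function field $K$. A common maximal subfield $K'$ defines a packet of torus orbits on the product of the $m$ adelic quotients. We prove that the packets of maximal orders equidistribute, with a power saving in the discriminant, subject only to the equality of reduced norms. We assume that the constant field is large in terms of $n$ and $m$, and that $K'/K$ is separable without intermediate fields. There is no splitting condition and no condition on the characteristic. It follows that the supersingular reductions of CM Drinfeld modules of rank $n$ at several primes become independent.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
An embedding of a quadratic field into a quaternion algebra turns ideal classes into points of an arithmetic quotient. These points equidistribute, by the work of Linnik and Duke \cite{Duke}. Michel and Venkatesh \cite{MV} conjectured that the images of one ideal class in the quotients attached to different algebras become independent. A typical result in this direction is the following.

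\begin{theorem}[see \cite{ALMW}]\label{almw}
Let $p_1,\dots,p_m,l_1,l_2$ be distinct odd primes. Consider an imaginary quadratic field of sufficiently large discriminant in which the $p_i$ are inert and $l_1,l_2$ split. Then every tuple of supersingular elliptic curves in characteristics $p_1,\dots,p_m$ is obtained by reducing one curve with complex multiplication by the ring of integers of this field.
\end{theorem}

Its proof combines Duke's theorem with the classification of joinings \cite{EL}, and gives no rate. For two quaternion algebras, Blomer and Brumley \cite{BB} obtained a logarithmic rate under the Riemann hypothesis.

Much less is known in degree $n\ge3$. For a single matrix algebra over $\mathbb Q$, the cubic case is due to Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}. There are entropy bounds in higher degree \cite{Kha}, and primitive totally real quartic and sextic fields were treated recently \cite{OAI}. Division algebras are singled out as an open case in \cite[\S1.6.5]{ELMV}, because they have no Eisenstein series. Over function fields, see \cite{ST,Saw,Sae} for $n=2$.

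This paper solves the simultaneous problem over function fields in every degree $n\ge3$, under the hypotheses of Theorem \ref{main}. Let $X$ be a smooth, projective, geometrically connected curve over $k=\mathbb F_q$, with function field $K$ and adele ring $\A$. Fix an idele $z$ of positive degree. Let $D_1,\dots,D_m$ be pairwise non-isomorphic central division algebras of degree $n$ over $K$, with maximal $\cO_X$-orders $\cD_i$. Put
\[
[G]=\prod_i D_i^\times\backslash D_i(\A)^\times/z^{\mathbb Z},\qquad G^1=\prod_i\SL_1(D_i).
\]
The space $[G]$ is compact. For an effective divisor $Z$ on $X$, let $U(Z)\subset\prod_i\widehat\cD_i^\times$ be the principal congruence subgroup. For a function $f$ on $[G]$, put
\[
f^\flat(g)=\int_{G^1(K)\backslash G^1(\A)}f(sg)\,ds .
\]
Here and below, invariant measures on compact spaces have mass one. The function $f^\flat$ depends only on the reduced norms of the components of $g$.

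Let $K'/K$ be separable of degree $n$, with curve $\pi:Y\to X$ and discriminant divisor of degree $2b$. Let $\iota_i:K'\to D_i$ be embeddings, and let $g=(g_i)$ satisfy $\iota_i(\widehat\cO_Y)\subset g_i\widehat\cD_ig_i^{-1}$. The \emph{packet} is the image of $[T]=K'^\times\backslash\A_{K'}^\times/z^{\mathbb Z}$ under $t\mapsto\iota(t)g=(\iota_i(t)g_i)_i$.

\begin{theorem}\label{main}
For $n\ge3$ and $m\ge1$ there are $q_0$ and $\delta>0$, depending only on $n$ and $m$, with the following property. Suppose that $q\ge q_0$ and that $K'/K$ has no intermediate field. Then for every function $f$ on $[G]/U(Z)$ and every character $\chi$ of $[T]$,
\[
\int_{[T]}(f-f^\flat)(\iota(t)g)\,\chi(t)\,dt\ \ll\ q^{-\delta b+mn^2\deg Z}\,\|f\|_\infty .
\]
The implied constant depends only on $X$, the $\cD_i$ and $z$.
\end{theorem}

Thus the only correlation between the $m$ components is that all $\iota_i(t)$ have the same reduced norm. The hypothesis on intermediate fields is automatic when $n$ is prime.

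For the applications, fix a place $\infty$ of $K$. Let $A$ be the ring of functions regular away from $\infty$, and $A'$ its integral closure in $K'$. For a right ideal class $I$ of an order in a definite algebra, let $\omega(I)$ be $|\Aut I|^{-1}$, rescaled so that the classes with a given reduced norm in $\Cl(A)$ have total weight one.

\begin{theorem}\label{classes}
Keep the hypotheses of Theorem \ref{main}, and assume that every $D_i\otimes K_\infty$ is a division algebra. Let $\Lambda_i\subset D_i$ be maximal $A$-orders containing $\iota_i(A')$. Let $I_i$ be right ideal classes of $\Lambda_i$, all with the same reduced norm in $\Cl(A)$. Then
\[
\frac{\#\{\mathfrak a\in\Cl(A'):\ \mathfrak a\Lambda_i\cong I_i\text{ for all }i\}}{\#\Cl(A')}
=\frac{\prod_i\omega(I_i)}{\#\Cl(A)}+O_{A,D_1,\dots,D_m}(q^{-\delta b}).
\]
\end{theorem}

\begin{theorem}\label{drinfeld}
Let $n\ge3$, $q\ge q_0$ and $A=\mathbb F_q[t]$. Fix distinct primes $\mathfrak p_1,\dots,\mathfrak p_m$ of $A$ and places of $\overline K$ above them. Let $K'\subset\overline K$ be separable of degree $n$, without intermediate fields, and with exactly one place above each of $\infty,\mathfrak p_1,\dots,\mathfrak p_m$. Reduce the rank $n$ Drinfeld modules with complex multiplication by $A'$ at the $m$ places. The resulting tuples equidistribute among all tuples of supersingular modules, weighted by $\prod_i|\Aut|^{-1}$, with error $\ll q^{-\delta b}$. In particular every tuple occurs once $b$ is large.
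\end{theorem}

The main points of the proof are as follows.
\begin{itemize}
\item We count points by combining cohomological vanishing in high degrees with an exponential bound for Betti numbers. This is the strategy of Shende and Tsimerman \cite{ST} and Sawin \cite{Saw} for $\mathrm{PGL}_2$, and Lefschetz theorems on loci of special divisors already appear in \cite{ST}.
\item Although $[G]$ is compact, the algebras split over $\overline k(X)$, so the moduli stack behind $[G]$ has a cusp over $\overline k$. We move the whole computation into this cusp. There we use contraction onto an unstable stratum, as Drinfeld and Gaitsgory do in \cite{DG}.
\item Over $\overline k$ the $m$ algebras become isomorphic, so independence cannot come from geometry alone. Proposition \ref{slopes} shows that a failure of transversality produces an isomorphism of small height between two of them. Such an isomorphism is unique, so it descends to $K$.
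\item The geometry is carried out only at a parahoric level. We reach arbitrary level by averaging over primes of small degree, an idea of Linnik that is developed in \cite{Ven}.
\end{itemize}

Section \ref{s1} describes ideals of division algebras as parabolic bundles. Section \ref{s2} turns the problem into a statement about the cohomology of an affine variety. Section \ref{s3} proves the transversality results, and Section \ref{s4} proves the cohomological statement. The theorems above are deduced in Section \ref{s5}.

\subsection*{Notations and assumptions}
Constants in $O(\cdot)$, and those named $C,\epsilon,\delta_j$, depend only on $n$ and $m$. Constants in $\ll$ may also depend on $X$, the $\cD_i$ and $z$. We may assume that $b$ is large. Then $K'/K$ is ramified and has no intermediate field, so $Y$ is geometrically connected. Put $\cA=\pi_*\cO_Y$. Then $\deg\cA=-b$ and $g_Y=b+1+n(g_X-1)$.

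We write $\mmin,\mmax$ for the extreme Harder--Narasimhan slopes of a bundle on $X$. The Harder--Narasimhan polygon is upper semicontinuous in families. A bundle with $\mmin>2g_X-1$ is globally generated and has no $H^1$.

Cohomology is taken over $\overline k$, with $\Ql$-coefficients and Tate twists omitted. For a nontrivial additive character $\psi$ of $k$, the Artin--Schreier sheaf on $\mathbf A^1$ and its pullbacks are denoted by $\Lp$. Besides the trace formula and Deligne's bound on weights \cite{Del}, we use three facts.
\begin{enumerate}
\item[(F1)] \cite[\S4.1]{BBD} Let $\cG\in{}^pD^{\ge j}$. On an affine variety, $H^i_c(\cG)=0$ for $i<j$. The restriction of $\cG$ to a Cartier divisor lies in ${}^pD^{\ge j-1}$. Cohomology with supports in a closed set $\Sigma$ vanishes in degrees below $j-\dim\Sigma$.
\item[(F2)] \cite[\S6]{Ver} Let $p$ be the projection of a vector bundle, and $\cG$ a complex on it that is equivariant for scaling. Then the restriction of $\cG$ to the zero section is $Rp_*\cG$.
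\item[(F3)] \cite[Theorem 12]{Katz} Let $V\subset\mathbf A^s$ be defined by $s'$ equations of degree at most $d$, and pull back $\Lp$ by a coordinate. Then $\sum_i\dim H^i_c(V,\Lp)\le3(d+3)^{s+s'}$.
\end{enumerate}

\section{Orders in division algebras over function fields}\label{s1}
\subsection{Auxiliary orders}
After conjugating the $\iota_i$, we may take $g$ in a fixed compact set. The orders $g_i\widehat\cD_ig_i^{-1}$ then lie in a fixed finite set. Replace the $\cD_i$ by these orders, and $f$ by $f(\,\cdot\,g)$. We may thus assume that
\[
g=1,\qquad \cA\subset\cD_i\quad\text{for all }i,
\]
and we drop $\iota$ from the notation. Let $\nu$ be the image in $[G]$ of the measure on $[T]$.

Let $R_0$ be the sum of the places at which some $D_i$ ramifies, and fix a place $v_0\notin R_0$. Call a closed point $y\in Y$ \emph{admissible} if $x=\pi(y)$ has the same degree as $y$, is unramified in $Y$, and is not in $R_0+v_0$. In that case $\cD_i\otimes k_x\cong M_n(k_x)$. The space $k_x^n$ is free of rank one over $\cA\otimes k_x$, so $y$ determines an $\cA$-stable line in it.

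Until Section \ref{s5}, fix admissible points $y,y'$ with distinct images $x,x'$. Let $\cH_i\subset\cD_i$ be the suborder preserving the two lines. It contains $\cA$. Put
\[
U=\prod_i\widehat\cH_i^\times,\qquad R=R_0+x+x',\qquad h=h_0+\deg x+\deg x'.
\]
Here $h_0$ is a large constant depending only on $X$, the $\cD_i$ and $z$. Each of the finitely many numbers below that depend only on these data is taken to be at most $h_0$.

\subsection{Ideals and parabolic bundles}
Let $\Bun_i$ be the stack of locally free right $\cH_i$-modules of rank one. Its $k$-points are the double cosets $D_i^\times\backslash D_i(\A)^\times/\widehat\cH_i^\times$. The reduced norm is a morphism from $\Bun_i$ to the Picard stack $\Pic(X)$.

Put $F=\overline k(X)$ and $F'=\overline k(Y)$. By Tsen's theorem $D_i\otimes_k\overline k\cong M_n(F)$. Fix a lattice $E_i^0\subset F^n$ stable under $\cD_i$, independently of $Y$. The order $\cH_i\otimes\overline k$ is hereditary. It is therefore the sheaf of endomorphisms of $E_i^0$ preserving certain partial flags at the points of $R$ \cite[\S39]{Rei}. So, over $\overline k$, the functor $I\mapsto I\otimes_{\cH_i}E_i^0$ identifies $\Bun_i$ with the stack of rank $n$ bundles with flags of these types. We call these \emph{parabolic bundles}. The reduced norm becomes $E\mapsto\det E\otimes(\det E_i^0)^{-1}$, which is a smooth morphism.

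A rank $n$ bundle with an action of $\cA$ is the direct image of a line bundle on $Y$. Hence $E_i^0=\pi_*\cN_i$ for a line bundle $\cN_i$ on $Y_{\overline k}$, and its flags are $\cA$-stable. A rational section of $\cN_i$ identifies $D_i\otimes\overline k$ with $\End_F(F')$, compatibly with $\iota_i$.

\subsection{Joining ideal classes by lines}
A \emph{line} is a family $(I_{e,i})_i\in\prod_i\Bun_i$, defined over $k$ and indexed by $e\in\mathbf A^1$, with the following properties.
\begin{enumerate}
\item[(L1)] Only one of the $m$ modules depends on $e$.
\item[(L2)] This module is given by an adelic element $\gamma(e)$ whose reduced norm is independent of $e$. The components of $\gamma(e)^{\pm1}$ are polynomials of degree $O(1)$ in $e$, and are constant away from $v_0,x,x'$.
\item[(L3)] There is a divisor $W\ge R$ of degree $O(h)$ such that $\cD_i(-W)\subset I_{e,i}\subset\cD_i(W)$ for all $i$ and $e$.
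\end{enumerate}
We represent each point of $[G]/U$ by the unique tuple of modules whose reduced norms have degree in $[0,n\deg z)$.

\begin{lemma}\label{lines}
Two points of $[G]/U$ that come from one $G^1(\A)$-orbit are joined by a chain of $m$ lines, each running from $e=0$ to $e=1$.
\end{lemma}
\begin{proof}
We move one factor at a time and omit the index $i$. Fix representatives $g_1,\dots,g_l$ for the finitely many classes in $D^\times\backslash D(\A)^\times/\widehat\cD^\times$ in our range of degrees. Suppose that $g_{j'}\in D^\times g_j\SL_1(D)(\A)\widehat\cD^\times$. By strong approximation \cite{Pra} we can fix $s\in\SL_n(K_{v_0})$ with $g_{j'}\in D^\times g_js\widehat\cD^\times$. These finitely many choices do not depend on $Y,y,y'$.

The group $\SL_n(\cO_x)\times\SL_n(\cO_{x'})$ is transitive on $\widehat\cD^\times/\widehat\cH^\times$. So our two points are represented by $g_ju$ and $g_jsu'$, with $u,u'$ in this group. Write $s,u,u'$ as products of $O(1)$ elementary matrices, integral ones in the case of $u$ and $u'$. Let $s(e),u(e),u'(e)$ be obtained by multiplying the off-diagonal entry of each factor by $e$. Then $\gamma(e)=g_j\,s(e)\,u(1-e)\,u'(e)$ has the required properties.
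\end{proof}

Given a line, we number the factors so that the first one moves. Let $E_{e,i}$ be the corresponding parabolic bundles over $\overline k$, and put $E_e=E_{e,1}$. By (L3),
\[
E_i^0(-W)\subset E_{e,i}\subset E_i^0(W).
\]
So the slopes of $E_{e,i}$ and the dimension of $\Aut E_{e,i}$ are $O(h)$. By (L2), $\det E_e$ does not depend on $e$. Moreover $\gamma(e)$ trivializes the family $E_e|_R$, together with its flags.

\section{The Picard stack and its connection to packets}\label{s2}
\subsection{The variety attached to a line}
The map $t\mapsto(\iota_i(t))_i$ is induced by the morphism of stacks
\[
\Pic(Y)\longrightarrow\prod_i\Bun_i,\qquad L\longmapsto(\pi_*L\otimes_\cA\cH_i)_i .
\]
Over $\overline k$ it sends $L$ to the bundles $E_i(L)=\pi_*(L\otimes\cN_i)$. Each component has the norm of $L$ as its reduced norm. So the morphism lifts to the smooth stack
\[
\mathfrak B=\Bun_1\times_{\Pic(X)}\cdots\times_{\Pic(X)}\Bun_m .
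\]

For a tuple $I=(I_i)$ over $k$, let $N(I)$ be the number of isomorphism classes of line bundles $L$ equipped with isomorphisms $\pi_*L\otimes_\cA\cH_i\cong I_i$ for all $i$. For a line, put
\[
V=\Pic(Y)\times_{\prod_i\Bun_i}\mathbf A^1 .
\]
The fibre of $V$ over $e\in k$ has $N(I_e)$ rational points.

\begin{proposition}\label{betti}
If $h\le b$, then $V$ is an affine scheme and $\sum_i\dim H^i_c(V,\Lp)\le C^b$.
\end{proposition}
\begin{proof}
We work over $\overline k$ and may assume that $V\neq\emptyset$. Put $\cA_i=\pi_*(\cN_i\otimes\cN_1^{-1})$, so that $\cA_1=\cA$. A point of $V$ gives maps $\phi_i:\cA_i\otimes E_e\to E_{e,i}$ with three properties.
\begin{enumerate}
\item[(a)] We have $\phi_1(1\otimes s)=s$, and $\phi_i(aa'\otimes s)=\phi_i(a'\otimes\phi_1(a\otimes s))$ for $a\in\cA$ and $a'\in\cA_i$.
\item[(b)] If a step of a flag of $E_i^0$ is the image of $\mathfrak aE_i^0$, where $\mathfrak a\subset\cA$ is an ideal, then $\phi_i(\mathfrak a\cA_i\otimes E_e)$ lands in the same step for $E_{e,i}$.
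\item[(c)] At one fixed point outside $W$, and for a fixed local generator $a'$ of $\cA_i$, the map $\phi_i(a'\otimes\cdot)$ has nonzero determinant.
\end{enumerate}
Conversely, by (a) we have $E_e=E_1(L)$ for some $L$, and $\phi_i$ is a map $E_i(L)\to E_{e,i}$. Its source and target have the same degree, because $V\ne\emptyset$. So it is an isomorphism by (c), and it respects the flags by (b). This description also holds in families.

We take as unknowns $e$, the inverses of the determinants in (c), and the maps
\[
\phi_i\in\Hom\big(\cA_i\otimes E_1^0(-W),E_i^0(W)\big).
\]
The line bundle $\cN_i\otimes\cN_1^{-1}$ has degree $O(h)$. Hence $\cA_i$ has degree $-b+O(h)$, and its line subsheaves have degree at most $O(h)$. So its slopes are $O(b)$, and it is generically spanned by $n$ line subsheaves of degree at least $-O(b)$. The displayed space therefore has dimension $O(b)$. The same is true of $\Hom(\cA\otimes\cA_i\otimes E_1^0(-3W),E_i^0(W))$, so (a) amounts to $O(b)$ equations of degree at most two.

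Condition (b), and the condition that $\phi_i$ maps $\cA_i\otimes E_e$ into $E_{e,i}$, concern jets along a bounded multiple of $W$. They give $O(h)$ equations, of degree $O(1)$ by (L2). Condition (c) gives $m$ equations of degree $n+1$. Now apply (F3).
\end{proof}

\subsection{Geometric form of the main theorem}
Theorem \ref{main} will be deduced from the next two statements.

\begin{theorem}\label{vanishing}
There are $\epsilon,\delta_1>0$ such that, if $h\le\epsilon b$, then for every line
\[
H^i_c(V,\Lp)=0\qquad\text{for }i>2b-\delta_1b .
\]
\end{theorem}

\begin{theorem}\label{parahoric}
There are $q_0$ and $\epsilon,\delta_2>0$ such that, if $q\ge q_0$ and $h\le\epsilon b$, then every function $\varphi$ on $[G]/U$ satisfies
\[
\nu(\varphi)-\nu(\varphi^\flat)\ll q^{-\delta_2b}\|\varphi\|_\infty .
\]
\end{theorem}

From now until \S\ref{count} we work over $\overline k$, and we assume that $h\le\epsilon b$ with $\epsilon$ sufficiently small.

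\section{Ingredients of the proof}\label{s3}
For $L\in\Pic(Y)$, put
\[
\mathfrak g_L=\Big\{(u_i)\in\bigoplus_i\mathcal End\,E_i(L):\ \operatorname{tr}u_1=\dots=\operatorname{tr}u_m\Big\},\qquad\cQ_L=\mathfrak g_L/\cA .
\]
The bundle $\mathfrak g_L$ has degree zero. The subsheaf $\cA$ is a subbundle, because it is integrally closed.

\begin{lemma}\label{smooth}
If $\mmin(\cQ_L)\ge2g_X+\deg R$, then $\Pic(Y)\to\mathfrak B$ is smooth at $L$.
\end{lemma}
\begin{proof}
Both stacks are smooth. The tangent map is $H^1(\cA)\to H^1(\mathfrak g')$, where $\mathfrak g'\subset\mathfrak g_L$ is the subsheaf preserving the flags. Its cokernel is $H^1(\mathfrak g'/\cA)$. This is a quotient of $H^1(\cQ_L(-R))$, which vanishes.
\end{proof}

\subsection{Subspaces of small height}\label{small}
Let $w\ge0$. Let $\cV$ be a direct sum of at most $m$ bundles $\mathcal End\,E$, where each $E$ has rank $n$ and its slopes differ by $O(h)$. Call a rational section of $\cV$ \emph{small} if its polar divisor has degree $O(w+h)$. Call a subspace of the generic fibre \emph{small} if it is spanned by small sections. The implied constants may grow at each of a bounded number of steps.

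The bundles $E$ and $E^\vee$ are generically spanned by line subsheaves of degrees at least $\mu(E)-O(h)$ and $-\mu(E)-O(h)$. Since $\deg\cV=0$, all slopes of $\cV$ are $O(h)$. This has two consequences.

First, a subbundle of $\cV$ of degree at least $-O(w+h)$ has $\mmin\ge-O(w+h)$. Its generic fibre is therefore small.

Second, $\cV$ contains a subsheaf $\cO(-W')^{\operatorname{rk}\cV}$ of colength $O(h)$, with $W'$ effective of degree $O(h)$. In the resulting basis, a section is small exactly when its coordinates are functions of degree $O(w+h)$. The structure constants of the multiplication have degree $O(h)$. By Cramer's rule, small subspaces are closed under projections, spans of products or brackets, centralizers and normalizers. Likewise, a linear map with small graph has a polar divisor of degree $O(w+h)$.

\begin{lemma}\label{primitive}
Suppose that $a\in F'\setminus F$ has, as a rational section of $\cA$, a polar divisor of degree $O(w+h)$. Then $b=O(w+h)$.
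\end{lemma}
\begin{proof}
The conjugates of $a$ under $\operatorname{Gal}(\overline k/k)$ generate an extension of $F$ which descends to an intermediate field of $K'/K$. So they generate $F'$. Hence $F'$ has an $F$-basis consisting of products of fewer than $n$ conjugates. This basis gives an injection $\cO(-W')^n\to\cA$ with $\deg W'=O(w+h)$. Therefore $b\le n\deg W'$.
\end{proof}

\subsection{Slopes for a general line bundle}
\begin{proposition}\label{slopes}
For a general line bundle $L$ of any given degree, $\mmin(\cQ_L)\ge b/C$.
\end{proposition}
\begin{proof}
The polygons of the $E_i(L)$ and of $\cQ_L$ are constant on a dense open set $\Omega$ of line bundles of the given degree. Let $w=\max(0,\mmin(\cQ_L))$ for $L\in\Omega$. It suffices to prove $b=O(w+h)$. We may therefore assume, by Lemma \ref{primitive}, that every small element of $F'$ lies in $F$. We shall reach a contradiction.

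\emph{Step 1: large gaps are invariant.} Choose $a\in F'^\times$ whose conjugates $a_1,\dots,a_n$ over $F$ are distinct and have distinct ratios $a_\alpha/a_\beta$ for $\alpha\ne\beta$. Let $\cV_\Delta$ be one of the bundles $E_i(L)$ or $\cQ_L$, where $L=\cO(\Delta)$. Its generic fibre does not depend on the divisor $\Delta$.

Suppose that the slope drops by more than $2$ at some vertex of its polygon, and let $\mathcal S_\Delta\subset\cV_\Delta$ be the subbundle at that vertex. Let $\Delta'=\Delta+y_1-y_2$, with both classes in $\Omega$. Then $\cV_\Delta(-\pi y_1-\pi y_2)\subset\cV_{\Delta'}$. The map
\[
\mathcal S_\Delta(-\pi y_1-\pi y_2)\to\cV_{\Delta'}/\mathcal S_{\Delta'}
\]
vanishes by comparison of slopes. So $\mathcal S_\Delta$ and $\mathcal S_{\Delta'}$ have the same generic fibre. For general $\Delta$ we can pass from $\Delta$ to $\Delta+\operatorname{div}a$ by such moves without leaving $\Omega$. Hence this generic fibre is stable under $a$, which acts by multiplication on $E_i(L)$ and by conjugation on $\cQ_L$.

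Since $F'=F[a]$, the polygon of $E_i(L)$ has no such vertex. Its slopes thus differ by at most $2n$, and \S\ref{small} applies to $\bigoplus_i\mathcal End\,E_i(L)$.

For $\cQ_L$ take the last such vertex, or the zero subbundle if there is none. The quotient has all slopes at most $w+O(1)$, so the preimage in $\mathfrak g_L$ has degree at least $-O(w+1)$. Let $\mathfrak h$ be the generic fibre of this preimage, and $\mathfrak g$ that of $\mathfrak g_L$. Then
\[
F'\subset\mathfrak h\subsetneq\mathfrak g ,
\]
and $\mathfrak h$ is small and stable under conjugation by $a$.

Extend scalars to a separable closure of $F$. Then $F'$ becomes the algebra $\mathfrak t$ of diagonal matrices, embedded diagonally in $\mathfrak{gl}_n^{\oplus m}$. Let $\varepsilon_{\alpha\beta}$ be the matrix units. A subspace stable under conjugation by $a$ is \emph{graded}: it is the sum of its diagonal part and of its parts in the positions $(\alpha,\beta)$, $\alpha\neq\beta$. Put
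\[
\mathfrak l=\{u\in\mathfrak{gl}_n^{\oplus m}:[u,\mathfrak h]\subset\mathfrak h\}.
\]
This is a graded Lie subalgebra containing $\mathfrak t$. It is defined over $F$ and is small.

\emph{Step 2: each projection $\mathfrak l_i$ is $\mathfrak{gl}_n$.} The space $\mathfrak l_i$ is spanned by the $\varepsilon_{\alpha\beta}$ with $(\alpha,\beta)$ in a reflexive and transitive relation. This relation is invariant under the Galois group, which permutes the indices transitively. It is therefore an equivalence relation. The centralizer of $\mathfrak l_i$ is a small subspace of $F'$, whose dimension is the number of classes. So there is only one class.

\emph{Step 3: each projection $\mathfrak l_{ij}$ to two factors contains $\mathfrak{sl}_n\oplus\mathfrak{sl}_n$.} By Step 2, the kernels of the two projections of $\mathfrak l_{ij}$ are ideals of $\mathfrak{gl}_n$. Since $n\ge3$, each of them contains $\mathfrak{sl}_n$ or consists of scalars. If one contains $\mathfrak{sl}_n$, the claim follows by taking brackets.

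Otherwise, the part of $\mathfrak l_{ij}$ in position $(\alpha,\beta)$ is spanned by a vector $(\varepsilon_{\alpha\beta},c_{\alpha\beta}\varepsilon_{\alpha\beta})$ with $c_{\alpha\beta}\ne0$. Brackets give $c_{\alpha\beta}c_{\beta\kappa}=c_{\alpha\kappa}$ for distinct indices. As $n\ge3$, this implies $c_{\alpha\beta}c_{\beta\alpha}=1$. So $\varepsilon_{\alpha\beta}\mapsto c_{\alpha\beta}\varepsilon_{\alpha\beta}$ extends to an algebra isomorphism $\theta$ that is the identity on $\mathfrak t$. The space $[\mathfrak l_{ij},\mathfrak l_{ij}]$ is the graph of $\theta$ on $\mathfrak{sl}_n$, and products of two of its elements span the whole graph. The graph is thus defined over $F$ and small. We obtain an isomorphism
\[
\theta:D_i\otimes\overline k\to D_j\otimes\overline k,\qquad\theta\circ\iota_i=\iota_j .
\]

By the Skolem--Noether theorem, $\theta$ is conjugation by some $u\in F'^\times$. Smallness gives $\mathcal End(uE_i(L))\subset\mathcal End(E_j(L))(W_1)$, with $W_1$ effective of degree $O(w+h)$. By the theory of elementary divisors, such an inclusion is equivalent to
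\begin{equation}\label{close}
E_j(L)(W_2-W_1)\subset uE_i(L)\subset E_j(L)(W_2)\quad\text{for some divisor }W_2\text{ on }X.
\end{equation}
These are inclusions of line bundles on $Y$, so they remain true with $L$ replaced by $\cO_Y$. Now $\cD_i\subset\mathcal End\,E_i^0\subset\cD_i(R_0)$, and similarly for $j$. Hence $\theta^{\pm1}$ has poles of degree $O(w+h)$ with respect to $\cD_i$ and $\cD_j$.

The orders and the embeddings are defined over $k$. So the Frobenius conjugate $\theta^\sigma$ has the same properties, and $\theta^{-1}\theta^\sigma$ is conjugation by some $u'\in F'^\times$. As in \eqref{close}, there are divisors $W_3,W_4$ with
\[
0\le\operatorname{div}u'+\pi^*W_4\le\pi^*W_3,\qquad\deg W_3=O(w+h).
\]
In particular $0\le\deg W_4\le\deg W_3$. By Riemann--Roch on $X$, some multiple of $u'$ by an element of $F^\times$ is small. So $u'\in F$ and $\theta^\sigma=\theta$. Then $\theta$ descends to an isomorphism $D_i\cong D_j$, which is excluded.

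\emph{Step 4: conclusion.} We argue as in Ribet's lemma. Fix $i$. For each $j\ne i$, the elements of $\mathfrak l$ with zero $j$-th component form an ideal whose $i$-th projection contains $\mathfrak{sl}_n$. Take the iterated bracket of these ideals. Since $\mathfrak{sl}_n$ is perfect, we find that $\mathfrak l\supset\mathfrak{sl}_n^{\oplus m}$. For $m=1$ this is already given by Step 2.

It follows that $\mathfrak h$ contains $[\mathfrak{sl}_n^{\oplus m},\mathfrak t]$, hence every off-diagonal matrix unit of every factor, hence $\mathfrak{sl}_n^{\oplus m}$. But $\mathfrak t+\mathfrak{sl}_n^{\oplus m}=\mathfrak g$, because the trace is nonzero on $\mathfrak t$. This contradicts $\mathfrak h\ne\mathfrak g$.
\end{proof}

\subsection{A large open set in the cusp}\label{cusp}
Fix a line, and let $w=b/C$ with $C\ge1$ as in Proposition \ref{slopes}. Choose an integer $r\equiv-\deg E_e\pmod n$ with $w/4\le r<w/4+n$. Tensoring all $E_{e,i}$ with one line bundle on $X$ does not change $V$. So we may assume that $\deg E_e=-r$. All slopes of $E_e$ are then $-r/n+O(h)$. Put
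\[
d_0=b-r,\qquad c=\lfloor r/4n^2\rfloor,\qquad S=\Sym^{d_0}Y .
\]
The number $c$ is at least a fixed positive multiple of $b$. Since $\epsilon$ is small, it exceeds every term $O(h)$ below.

We map $S$ to $\Pic(Y)$ by $\Delta\mapsto\cO(\Delta)\otimes\cN_1^{-1}$, and write $\cQ_\Delta$ for the bundle $\cQ_L$ at the image. The first bundle attached to $\Delta$ is $E_\Delta=\pi_*\cO(\Delta)$. It has degree $-r$ and contains $\cO_X$, so it is very unstable.

Let $S^\circ\subset S$ be the open set of $\Delta$ such that
\begin{enumerate}
\item[(i)] $\mmin(\cQ_\Delta)\ge w/2-2c$, and
\item[(ii)] for $0\le j<n$, subsheaves of $E_\Delta$ of rank $j+1$ have degree at most $j\big(1-\frac r{n-1}\big)+c$.
\end{enumerate}

\begin{proposition}\label{good}
The complement of $S^\circ$ in $S$ has dimension less than $d_0-c$.
\end{proposition}
\begin{proof}
Adding or removing one point of a divisor changes $\mmin(\cQ)$ by at most $1$. A general line bundle of degree $g_Y$ is effective. Remove $g_Y-d_0=r+O(h)$ points from its divisor. By Proposition \ref{slopes}, this gives a point of $S$ with $\mmin(\cQ)\ge w/2$. Let $S'\ne\emptyset$ be the open set of all such points.

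Let $\mathfrak P$ be the stack of rank $n$ bundles of degree $-r$ with a nonzero section. It is open in a vector bundle stack over the stack of coherent sheaves of rank $n-1$ and degree $-r$. The latter is smooth and connected \cite[Appendix]{Hof}, so $\mathfrak P$ is irreducible. The map $S\to\mathfrak P$ is a base change of $L\mapsto E_1(L)$. By Lemma \ref{smooth} it is smooth on $S'$, so the image of $S'$ is open and dense.

Now $\mathfrak P$ contains $\cO\oplus Q_0$, where $Q_0$ is a sum of $n-1$ line bundles whose degrees differ by at most one. This bundle satisfies the open condition (ii) with $0$ in place of $c$. Hence so does $E_{\Delta_0}$ for some $\Delta_0\in S'$.

Choose an effective divisor $\Delta_1\le\Delta_0$ of degree $d_0-c$. We claim that $\Delta_1+\Sym^cY\subset S^\circ$. Indeed, $\Delta_1+\Delta_2$ differs from $\Delta_0$ by at most $2c$ points, which gives (i). Also $E_{\Delta_1+\Delta_2}$ lies in $\pi_*\cO(\Delta_0+\Delta_2)$, which contains $E_{\Delta_0}$ with colength $c$. This gives (ii).

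The subvariety $\Delta_1+\Sym^cY$ is obtained from $S$ by cutting $d_0-c$ times with a Cartier divisor $y_1+\Sym^{j-1}Y\subset\Sym^jY$. Each such divisor has affine complement. So this subvariety meets every closed subset of $S$ of dimension at least $d_0-c$. It does not meet $S\setminus S^\circ$.
\end{proof}

For $\Delta\in S^\circ$, let $M\subset E_\Delta$ be the saturation of $\cO_X$, and put $Q=E_\Delta/M$. By (ii),
\begin{equation}\label{gap}
\deg M\ge0,\qquad\mmax(Q)\le1-\frac r{n-1}+c\le-\frac rn-2c .
\end{equation}
By (i) and Lemma \ref{smooth}, $\Pic(Y)\to\mathfrak B$ is smooth at the image of $\Delta$.

\section{Counting points}\label{s4}
\subsection{Subbundles of corank one}
Recall that the family $E_e|_R$ is trivialized. Let $Q$ be a bundle of rank $n-1$, and let $\lambda:Q|_R\to E_e|_R$ be injective and independent of $e$. Let $V_{Q,\lambda}$ be the variety of pairs $(e,a)$, where $a:Q\to E_e$ is injective on every fibre and $a|_R=\lambda$. Put $\chi_Q=\chi(\mathcal Hom(Q,E_e)(-R))$.

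\begin{lemma}\label{segal}
Let $u\ge0$ be an integer, and suppose that $\mmax(Q)\le\mmin(E_e)-u-2g_X-\deg R$ for all $e$. Then $H^i_c(V_{Q,\lambda},\Lp)=0$ for $i>2\chi_Q-u+2$.
\end{lemma}
\begin{proof}
Let $H_Q$ be the variety of all pairs $(e,a)$ with $a|_R=\lambda$. By Serre duality $H^1(\mathcal Hom(Q,E_e)(-R))=0$. So $H_Q$ is a bundle of affine spaces of dimension $\chi_Q$ over $\mathbf A^1$. This settles the case $u=0$, and shows that $H^*_c(H_Q,\Lp)=0$.

We use induction on $u$. Since $R\neq\emptyset$, each $a$ is injective as a map of sheaves. Let $H^{(j)}\subset H_Q$ be the closed set where $a(Q)$ has colength at least $j$ in its saturation. The bundles $Q'\supset Q$ with $Q'/Q$ of length $j$, supported outside $R$, form a variety of dimension $(n-1)j$. For $j\le u$, each of them satisfies the hypothesis with $u-j$, and $\chi_{Q'}=\chi_Q-nj$.

The total space of the $H_{Q'}$ maps onto $H^{(j)}$. This map is proper, since Quot schemes are proper and $a$ cannot extend at a point of $R$. Over $H^{(j)}\setminus H^{(j+1)}$ it is bijective, and the preimage is the total space of the $V_{Q',\lambda}$. So for $1\le j<u$, the compactly supported cohomology of this stratum vanishes above degree
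\[
2(n-1)j+2(\chi_Q-nj)-(u-j)+2\ \le\ 2\chi_Q-u+1 .
\]
The same bound holds for $H^{(u)}$, whose dimension is at most $\chi_Q-u+1$. It therefore holds for $H^{(1)}$. Finally $H^i_c(V_{Q,\lambda},\Lp)=H^{i-1}_c(H^{(1)},\Lp)$.
\end{proof}

\subsection{Stalks in the cusp}
For a scheme $B$ of finite type over $\mathfrak B$, put
\[
V_B=B\times_{\prod_i\Bun_i}\mathbf A^1,\qquad\cK_B=R(V_B\to B)_!\Lp,\qquad\cG_B=R\mathcal Hom(\cK_B,\Ql).
\]
The formation of $\cK_B$ commutes with every base change, and that of $\cG_B$ with smooth base change.

Take $d$ very large and fix $y_0\in Y$. Put $P=\Sym^dY$, and embed $S$ in $P$ by adding $(d-d_0)y_0$. The map $S\to\Pic(Y)$ extends to $P$ by
\[
\Delta\mapsto\cO(\Delta-(d-d_0)y_0)\otimes\cN_1^{-1}.
\]
This makes $P$ the complement of the zero section in a vector bundle of rank $d-g_Y+1$ over a component of the stack $\Pic(Y)$.

\begin{proposition}\label{stalk}
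At every point of $S^\circ$, the stalk of $\cG_P$ vanishes in degrees below $c-O(h)$.
\end{proposition}
\begin{proof}
Let $\Delta\in S^\circ$. The map $P\to\mathfrak B$ is smooth at $\Delta$. So we may compute the stalk on any smooth chart of $\mathfrak B$ through the same point. We construct such a chart.

Let $M,Q$ be as in \eqref{gap}. These inequalities imply
\begin{equation}\label{van}
\Hom(M,Q)=0,\qquad H^1(\mathcal Hom(Q,M)(-R))=0 .
\end{equation}
At each $v\in R$, choose a basis of the fibre of $E_\Delta$ which is adapted to the flag and contains a generator of $M_v$. By \eqref{van} there is a splitting $E_\Delta=Q\oplus M$ in which $Q_v$ is spanned by the other basis vectors. Let $j_v$ be the index of the first step of the flag that is not contained in $Q_v$.

Let $\mathfrak E$ be the stack of exact sequences $0\to Q\to E\to M\to0$ of bundles, with $E\in\Bun_1$, which have the same ranks, degrees and indices $j_v$, and satisfy \eqref{gap}. By \eqref{van}, the space of subbundles $Q\subset E$ is smooth over $\Bun_1$, and so is its evaluation map at $R$. Fixing the $j_v$ means taking the preimage of a smooth Schubert stratum. Hence $\mathfrak E\to\Bun_1$ is smooth.

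Fix $M$, $Q$ and the flags induced on the $Q_v$. Let $Q^-\subset Q$ be the subsheaf of sections whose value at each $v$ lies in the $j_v$-th step. Giving $E$ with its flags is the same as giving an extension of $M$ by $Q$, together with a map $E\to Q/Q^-$ extending the projection of $Q$. This is an element of $\operatorname{Ext}^1(M,Q^-)$.

Since $\det E=\det Q\otimes M$, the stack $\mathfrak E\times_{\Bun_1}\mathfrak B$ is therefore a vector bundle. Its base classifies $M$, $Q$ with its flags, the parabolic bundles $E_2,\dots,E_m$, and the identifications of their reduced norms. Its rank is
\[
\rho=\dim\operatorname{Ext}^1(M,Q^-)=\deg\mathcal Hom(Q,M)+O(h)=\chi_Q+O(h).
\]
Pull it back to a smooth chart $B$ of the base. We obtain a vector bundle $p:\mathbf E\to B$ and a smooth map $\mathbf E\to\mathfrak B$. The image of $\Delta$ in $\mathfrak B$ comes from a point of the zero section.

Scaling an extension class does not change the parabolic bundle $E$. So the scaling action lifts to $V_{\mathbf E}$ and preserves $e$, and $\cG_{\mathbf E}$ is equivariant. By (F2) and duality,
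\begin{equation}\label{contract}
\cG_{\mathbf E}|_B=Rp_*\cG_{\mathbf E}=R\mathcal Hom(Rp_!\cK_{\mathbf E},\Ql)[-2\rho].
\end{equation}

A stalk of $Rp_!\cK_{\mathbf E}$ is the compactly supported cohomology of a fibre of $V_{\mathbf E}\to B$. A point of this fibre consists of:
\begin{itemize}
\item a value $e$ and a subbundle $a:Q\to E_e$ compatible with the flags;
\item isomorphisms $\det E_e\cong\det Q\otimes M$, and $E_i\cong E_{e,i}$ for $i\ge2$.
\end{itemize}
By (L1) and (L2), the data in the second item form a variety of dimension $O(h)$ that does not depend on $(e,a)$. Compatibility with the flags is a condition on $\lambda=a|_R$ alone, and $\lambda$ ranges over a variety of dimension $O(h)$. So the fibre maps to a variety of dimension $O(h)$, with fibres $V_{Q,\lambda}$.

By \eqref{gap}, Lemma \ref{segal} applies with $u=c$. Hence $Rp_!\cK_{\mathbf E}$ lies in degrees at most $2\rho-c+O(h)$. The proposition follows from \eqref{contract}.
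\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}
The fibres of $V_P\to P$ have dimension $O(h)$, so $\cK_P\in{}^pD^{\le d+h'}$ with $h'=O(h)$. Since $P$ is smooth and projective of dimension $d$, duality gives
\[
\cG_P\in{}^pD^{\ge d-h'},\qquad H^i(P,\cG_P)=H^{2d-i}_c(V_P,\Lp)^\vee .
\]

Let $P_j=\Sym^jY$, embedded in $P$ by adding $(d-j)y_0$. Then $P_{j-1}$ is a Cartier divisor in $P_j$ with affine complement. By (F1) and descending induction, $\cG_P|_{P_j}\in{}^pD^{\ge j-h'}$, and restriction from $P_j$ to $P_{j-1}$ is injective on $H^i$ for $i<j-h'$. So restriction from $P$ to $S=P_{d_0}$ is injective for $i<d_0-h'$.

By (F1) and Proposition \ref{good}, restriction from $S$ to $S^\circ$ is injective for $i<c-h'$. By Proposition \ref{stalk}, $H^i(S^\circ,\cG_P)=0$ for $i<c-O(h)$. As $c\le d_0$, we conclude that
\[
H^i_c(V_P,\Lp)=0\qquad\text{for }i>2d-c+O(h).
\]

The space $V_P$ is the complement of the zero section in a vector bundle of rank $d-g_Y+1$ over $V$. This gives an exact sequence
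\[
H^i_c(V_P,\Lp)\to H_c^{i-2(d-g_Y+1)}(V,\Lp)\to H^i_c(V,\Lp).
\]
For $i$ in the above range the last term vanishes, because $d$ is very large. Hence $H^i_c(V,\Lp)=0$ for $i>2g_Y-c+O(h)=2b-c+O(h)$. Since $c$ is at least a fixed multiple of $b$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{parahoric}}\label{count}
We return to the field $k$. By the trace formula, Deligne's bound, Proposition \ref{betti} and Theorem \ref{vanishing}, every line satisfies
\[
\Big|\sum_{e\in k}\psi(e)N(I_e)\Big|\le\eta:=C^bq^{b-\delta_1b/2}
\]
for all nontrivial $\psi$. Fourier inversion gives $|N(I_0)-N(I_1)|\le2\eta$, where $I_0,I_1$ are the tuples at $e=0,1$. View $N$ as a function on $[G]/U$. Lemma \ref{lines} then gives $|N-N^\flat|\le2m\eta$.

Let $H$ be the order of $\Pic(Y)(k)/z^{\mathbb Z}$. A point $I\in[G]/U$ has $\nu$-mass $(q-1)N(I)/(H|\Aut I|)$. Its Haar mass is $1/(\mathfrak m|\Aut I|)$, where $\mathfrak m=\sum_I|\Aut I|^{-1}\ll q^{O(h)}$. The operator $\flat$ is an orthogonal projection that commutes with right translations. Therefore
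\[
\nu(\varphi)-\nu(\varphi^\flat)=\frac{(q-1)\mathfrak m}{H}\int_{[G]}\varphi\,(N-N^\flat).
\]
By Weil's theorem, $H\ge(\sqrt q-1)^{2g_Y}\ge(q/4)^{g_Y}$ for $q\ge4$. So the right side is
\[
\ll(4C)^bq^{-\delta_1b/2+O(h)}\|\varphi\|_\infty .
\]
Choose $q_0\geq4$ with $4C\le q_0^{\delta_1/8}$, and decrease $\epsilon$ until the term $O(h)$ is at most $\delta_1b/8$. The theorem holds with $\delta_2=\delta_1/4$. \qed

\section{Proof of the main theorems}\label{s5}
\subsection{Proof of Theorem \ref{main}}
Replacing $f$ by $f-f^\flat$ and rescaling, we may assume that $f^\flat=0$ and $|f|\le1$. We may also assume $\deg Z\le b$.

Define a probability measure $\mu$ on $[G]$ by $\mu(\varphi)=\nu(\varphi^\flat)$. It is an average of the invariant measures on orbits of $G^1(\A)$. It is invariant under right translation by $G^1(\A)$ and by $\A_{K'}^\times$. For an admissible point $y$ above $x$, let $t_y\in\A_{K'}^\times$ be the inverse of a uniformizer at $y$. Put $q_x=q^{\deg x}$. The next estimate follows Howe's method \cite[Chapter V]{HT}; we give the proof since we allow every characteristic.

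\begin{lemma}\label{howe}
Let $\varphi_1,\varphi_2$ be continuous functions on $[G]$, invariant under $G^1(\cO_x)$, with $\varphi_1^\flat=0$. Then in $L^2(\mu)$ we have
\[
|\langle t_y\varphi_1,\varphi_2\rangle|\le2q_x^{-1/2}\|\varphi_1\|\,\|\varphi_2\| .
\]
\end{lemma}
\begin{proof}
By strong approximation, a vector fixed by $G^1(K_x)=\SL_n(K_x)^m$ is fixed by $G^1(\A)$. It is therefore orthogonal to $\varphi_1$. The orthogonal complement of these vectors is an orthogonal sum of $m$ subspaces, stable under $G^1(K_x)$ and $t_y$, such that the $i$-th has no nonzero vector fixed by the $i$-th factor. By the Cauchy--Schwarz inequality it suffices to treat the components of $\varphi_1,\varphi_2$ in one such subspace.

In a suitable basis of $\cO_x^n$, the $i$-th component of $t_y$ is $\operatorname{diag}(1,\varpi^{-1},1,\dots,1)$. Consider, in the $i$-th factor, the group $K_x^{n-1}$ of unipotent matrices whose off-diagonal entries lie in the first row. Let $\mathsf P$ be its projection-valued spectral measure on the dual $K_x^{n-1}$. By the Howe--Moore theorem \cite{HM}, this group has no nonzero fixed vector, so $\mathsf P(\{0\})=0$.

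Put $B_j=\{\xi:|\xi_j|<\max_l|\xi_l|\}$ for $j=1,2$. Since $n\ge3$, the group $\SL_{n-1}(\cO_x)$ is transitive on each sphere in $K_x^{n-1}$. The set $B_j$ has relative volume at most $1/q_x$ in each sphere. Hence $\|\mathsf P(B_j)\varphi_j\|\le q_x^{-1/2}\|\varphi_j\|$.

The element $t_y$ multiplies $\xi_1$ by $\varpi^{-1}$. So it carries every nonzero $\xi\notin B_1$ into $B_2$. Therefore
\[
\langle t_y\varphi_1,\varphi_2\rangle=\langle t_y\mathsf P(B_1)\varphi_1,\varphi_2\rangle+\langle t_y(1-\mathsf P(B_1))\varphi_1,\mathsf P(B_2)\varphi_2\rangle .
\]
Each term is at most $q_x^{-1/2}\|\varphi_1\|\|\varphi_2\|$ in absolute value.
\end{proof}

Let $j=\lfloor\epsilon b/4\rfloor$, with $\epsilon$ as in Theorem \ref{parahoric}. For large $b$ we have $h_0+2j\le\epsilon b$. By Weil's theorem, $Y$ has $q^j/j$ closed points of degree $j$, up to an error $\ll bq^{j/2}$. The number of those that are inadmissible or lie above $Z$ is $\ll q^{j/2}+b$. So there is a set $\mathcal P$ of $\gg q^j/j$ admissible points of degree $j$, whose images are distinct and lie outside $Z$. Put
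\[
\Phi(g)=\frac1{|\mathcal P|}\sum_{y\in\mathcal P}\chi(t_y)f(gt_y),\qquad\Psi(g)=\sum_{u\in U(0)/U(Z)}|\Phi(gu)|^2 .
\]
Here the representatives $u$ are supported at $Z$, so they commute with the $t_y$. Their number is $J\le q^{mn^2\deg Z}$. By invariance of the measure on $[T]$,
\[
\Big|\int_{[T]}f\chi\Big|^2=\Big|\int_{[T]}\Phi\chi\Big|^2\le\nu(|\Phi|^2)\le\nu(\Psi).
\]

The function $\Psi$ is the average over $y,y'\in\mathcal P$ of $\chi(t_y)\overline{\chi(t_{y'})}\Psi_{y,y'}$, where
\[
\Psi_{y,y'}(g)=\sum_uf(gut_y)\overline{f(gut_{y'})},\qquad|\Psi_{y,y'}|\le J .
\]
The terms with $y=y'$ contribute at most $J/|\mathcal P|$.

Let $y\ne y'$. The group $U$ attached to $y,y'$ stabilizes the lattices $t_y\cO_x^n$ and $t_{y'}\cO_{x'}^n$ in every factor. The sum over $u$ removes the level at $Z$. So $\Psi_{y,y'}$ is $U$-invariant, and Theorem \ref{parahoric} gives
\[
\nu(\Psi_{y,y'})-\mu(\Psi_{y,y'})\ll Jq^{-\delta_2b}.
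\]
Lemma \ref{howe}, applied to $\varphi_1=f(\,\cdot\,u)$ and $\varphi_2=f(\,\cdot\,ut_{y'})$, gives $|\mu(\Psi_{y,y'})|\le2Jq^{-j/2}$. Altogether
\[
\Big|\int_{[T]}f\chi\Big|^2\ll q^{mn^2\deg Z}\big(jq^{-j}+q^{-j/2}+q^{-\delta_2b}\big).
\]
This proves Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{classes}}
Take for $z$ a uniformizer at $\infty$. Extend $\Lambda_i$ to $\cD_i$ by the unique maximal order of $D_i\otimes K_\infty$. Then $\cA\subset\cD_i$, and the $\cD_i$ lie in finitely many conjugacy classes. The tuples of ideal classes form the quotient of $[G]$ by $\prod_i(D_i\otimes K_\infty)^\times\widehat\Lambda_i^\times$. Apply Theorem \ref{main} with $Z=0$ and $\chi=1$ to the indicator function $f$ of $(I_i)_i$.

The reduced norm maps $D_i^\times$ onto $K^\times$, and $(D_i\otimes K_\infty)^\times\widehat\Lambda_i^\times$ onto $K_\infty^\times\widehat A^\times$ \cite[Chapters X, XI]{Weil}. So $f^\flat$ is the average of $f$ over the tuples with given norm classes. Hence $f^\flat(\iota(t))$ equals $\prod_i\omega(I_i)$ if the norm of $t$ lies in the common norm class of the $I_i$, and is zero otherwise. The extension $K'/K$ has no nontrivial unramified subextension. By class field theory the norm $\Cl(A')\to\Cl(A)$ is onto, so the first case has measure $1/\#\Cl(A)$. \qed

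\subsection{Proof of Theorem \ref{drinfeld}}
The modules in question are the Drinfeld $A'$-modules of rank one over $\overline K$. They have potentially good reduction everywhere, and they form a principal homogeneous space under $\Cl(A')$ \cite{Hay}. Fix one of them, $\phi$. Its reduction $\phi_i$ is supersingular, since $A'$ has only one prime above $\mathfrak p_i$.

By \cite[\S4]{Gek}, $\Lambda_i=\End\phi_i$ is a maximal order in a central division algebra of degree $n$. This algebra is ramified exactly at $\mathfrak p_i$ and $\infty$, and remains a division algebra at both. Moreover $I\mapsto I*\phi_i$ is a bijection from left ideal classes of $\Lambda_i$ to supersingular modules, and it preserves the orders of the automorphism groups.

The reduction of $\mathfrak a*\phi$ is $(\Lambda_i\mathfrak a)*\phi_i$, since both are the quotient of $\phi_i$ by its $\mathfrak a$-torsion subscheme. The $m$ algebras have different ramification, so they are pairwise non-isomorphic. Since $\Cl(A)$ is trivial, Theorem \ref{classes}, applied to the opposite algebras, gives the result. \qed

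\begin{thebibliography}{ELMV11}
\bibitem[ALMW22]{ALMW} M. Aka, M. Luethi, Ph. Michel and A. Wieser, Simultaneous supersingular reductions of CM elliptic curves, \emph{J. Reine Angew. Math.} 786 (2022).
\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).
\bibitem[BB24]{BB} V. Blomer and F. Brumley, Simultaneous equidistribution of toric periods and fractional moments of $L$-functions, \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem[Del80]{Del} P. Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980).
\bibitem[DG15]{DG} V. Drinfeld and D. Gaitsgory, Compact generation of the category of D-modules on the stack of $G$-bundles on a curve, \emph{Camb. J. Math.} 3 (2015).
\bibitem[Duk88]{Duke} W. Duke, Hyperbolic distribution problems and half-integral weight Maass forms, \emph{Invent. Math.} 92 (1988).
\bibitem[EL19]{EL} M. Einsiedler and E. Lindenstrauss, Joinings of higher rank torus actions on homogeneous spaces, \emph{Publ. Math. IH\'ES} 129 (2019).
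\bibitem[ELMV11]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, Distribution of periodic torus orbits and Duke's theorem for cubic fields, \emph{Ann. of Math.} 173 (2011); arXiv:0708.1113.
\bibitem[Gek91]{Gek} E.-U. Gekeler, On finite Drinfeld modules, \emph{J. Algebra} 141 (1991).
\bibitem[Hay79]{Hay} D. Hayes, Explicit class field theory in global function fields, in \emph{Studies in Algebra and Number Theory}, Academic Press, 1979.
\bibitem[Hof10]{Hof} N. Hoffmann, Moduli stacks of vector bundles on curves and the King--Schofield rationality proof, in \emph{Cohomological and Geometric Approaches to Rationality Problems}, Birkh\"auser, 2010.
\bibitem[HM79]{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979).
\bibitem[HT92]{HT} R. Howe and E.-C. Tan, \emph{Non-Abelian Harmonic Analysis}, Springer, 1992.
\bibitem[Kat01]{Katz} N. Katz, Sums of Betti numbers in arbitrary characteristic, \emph{Finite Fields Appl.} 7 (2001), 29--44.
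\bibitem[Kha15]{Kha} I. Khayutin, Arithmetic of double torus quotients and the distribution of periodic torus orbits, arXiv:1510.08481.
\bibitem[MV06]{MV} Ph. Michel and A. Venkatesh, Equidistribution, $L$-functions and ergodic theory: on some problems of Yu. Linnik, \emph{Proceedings of the ICM}, Madrid, 2006.
\bibitem[Ope26]{OAI} OpenAI, Equidistribution of primitive quartic torus packets for arbitrary orders; Equidistribution of primitive sextic torus packets. Preprints, 2026, github.com/openai/math.
\bibitem[Pra77]{Pra} G. Prasad, Strong approximation for semi-simple groups over function fields, \emph{Ann. of Math.} 105 (1977).
\bibitem[Rei75]{Rei} I. Reiner, \emph{Maximal Orders}, Academic Press, 1975.
\bibitem[Sae26]{Sae} F. M. Saettone, Duke for Drinfeld, arXiv:2606.21163.
\bibitem[Saw19]{Saw} W. Sawin, Bounds for the stalks of perverse sheaves in characteristic $p$ and a conjecture of Shende and Tsimerman, with an appendix by J. Tsimerman, arXiv:1907.04850.
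\bibitem[ST13]{ST} V. Shende and J. Tsimerman, Equidistribution on the space of rank two vector bundles over the projective line, arXiv:1307.8237.
\bibitem[Ven10]{Ven} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010).
\bibitem[Ver83]{Ver} J.-L. Verdier, Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee, \emph{Ast\'erisque} 101--102 (1983).
\bibitem[Wei74]{Weil} A. Weil, \emph{Basic Number Theory}, third edition, Springer, 1974.
\end{thebibliography}
\end{document}
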